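# Testing for a Hidden Renewal Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independent observations have law $Q$ at the times of an unobserved renewal process and law $P$ at all other times. We ask when they can be told apart from pure noise. Suppose that the expected number of renewals has growth exponent $\alpha\in(0,1/2]$. We prove that detection is possible if the partition function of some finite window has $L^{1/(1-\alpha)}$ norm larger than one. Apart from one borderline value of $\chi^2(Q,P)$, it is impossible otherwise. This locates the phase transition in random coin tossing discovered by Levin, Pemantle and Peres. We also show that both behaviors occur at the critical bias, and that a detectable bias can be distinguished from every other bias. The same criterion is necessary and sufficient for the quenched and annealed critical points of the disordered pinning model to differ. On a finite alphabet, the boundary is attained by a test that knows neither $Q$ nor the renewal law.

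## 1 Introduction

Random coin tossing is a basic model of a weak signal at hidden locations. Let $\tau=\{0=\tau_0<\tau_1<\cdots\}$ be a renewal process whose gaps have law $K$ on the positive integers, and let $u_n=\mathbf P(n\in\tau)$. A $\pm1$ coin with mean $\theta$ is tossed at renewal times, and a fair coin at all other times. Only the tosses are observed, and their law is denoted by $\mu_\theta$. Harris and Keane [16] proved that $\mu_\theta\perp\mu_0$ for all $\theta\ne0$ if $\sum u_n^2=\infty$, and that $\mu_\theta\ll\mu_0$ if
$$|\theta|<\theta_2:=\Big(\sum_{n\ge1}u_n^2\Big)^{-1/2}.\tag{1}$$
Levin, Pemantle and Peres [22] discovered that there can be a phase transition in $\theta$. When $u_n\asymp n^{\alpha-1}$ with $0<\alpha<1/2$, they used long runs to show that $\mu_\theta\perp\mu_0$ if
$$|\theta|>\frac{2^{1-\alpha}}{\max_{i\ge1}u_i}-1.\tag{2}$$
Their work leaves three questions open. Where between (1) and (2) is the transition? What happens at the critical bias? Does $\mu_\theta\perp\mu_0$ imply $\mu_\theta\perp\mu_{\theta'}$ for every $\theta'\neq\theta$?

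We study these questions for general distributions $P$ and $Q$. Given $\tau$, let $X_1,X_2,\dots$ be independent, with $X_n\sim Q$ for $n\in\tau$ and $X_n\sim P$ otherwise. Write $\mu_Q$ for the law of $X$, and consider
$$H_0:X\sim\mu_P\quad\text{vs.}\quad H_1:X\sim\mu_Q.\tag{3}$$
Let $R_n$ be the smallest sum of Type-I and Type-II errors of a test based on $X_1,\dots,X_n$. It is nonincreasing in $n$, and it tends to zero if and only if $\mu_Q\perp\mu_P$. With $w=dQ/dP$ and $w_j=w(X_j)$, define
$$W_n=\mathbf E\prod_{j\in\tau\cap[1,n]}w_j,\qquad Z_n=\mathbf E\Big[\mathbf 1_{\{n\in\tau\}}\prod_{j\in\tau\cap[1,n]}w_j\Big],$$
where $\mathbf E$ averages over $\tau$ only. Then $W_n$ is the likelihood ratio for (3).

The variables $W_n$ and $Z_n$ are also the partition functions of the disordered pinning model at its annealed critical point [15]. A central question for that model is whether disorder moves the critical point. For $\alpha<1/2$, it does not in the $L^2$ region, which corresponds to (1) [1, 21, 23], while sufficiently strong unbounded disorder does [24]. So the same gap appears there.

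The main result of this paper closes both gaps. Set
$$U_n=\sum_{k=0}^nu_k,\qquad \alpha=\limsup_{n\to\infty}\frac{\log U_n}{\log n},\qquad s_\alpha=\frac1{1-\alpha}.$$
For $0<\alpha\le1/2$, we show that the boundary is given by the condition
$$\mathbb E Z_m^{s_\alpha}>1\quad\text{for some }m\ge1,\tag{C}$$
where $\mathbb E$ is expectation under $H_0$. For the testing problem, no regularity of $K$ is needed. If $\alpha>1/2$, then $\sum u_n^2=\infty$ by the Cauchy–Schwarz inequality, which is the case settled for coins in [16]. We do not determine the boundary for $\alpha=0$.

Our starting point is an idea that Gao and Ma [14] used to compare two clusterings. They approximate a likelihood ratio between latent-variable mixtures by keeping the largest terms, and then count the observations at which it is large. We apply the counting step to windows of logarithmic length. This produces the exponent $s_\alpha$, and its error bounds are strong enough to shift the pinning critical point. For the converse, we show that outside the $L^2$ region the likelihood ratio $W_N$ has moments of the same order as $\max_{n\le N}Z_n$.

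**Related works.** Counting exceedances is the principle behind higher criticism [12]. Its likelihood ratio version was proposed in [14] and studied further in [20]. Other detection problems with hidden paths appear in [3, 4].

For pinning, Berger and Lacoin [5] proved that arbitrarily weak disorder shifts the critical point exactly when $\sum u_n^2=\infty$. Cheliotis and den Hollander [10] characterized the shift through specific relative entropies of infinite processes, and deduced bounds on the threshold. The $L^2$ bound can be refined by conditioning on one replica [6]. Alexander and Berger [2] showed that this conditioning changes the critical point of the two-replica model for $\alpha<2/5$. We are not aware of an earlier finite-window characterization, or of an earlier proof that the detection and pinning thresholds coincide.

The closest precedent in method is the theorem of Junk and Lacoin [18] that strong and very strong disorder coincide for directed polymers. They also use rare large point-to-point partition functions, and their exponent $1+2/d$ plays the role of $s_\alpha$. The restart argument in Lemma 6.3 follows Junk [17], and the quadratic functional behind Lemma 3.1 goes back to Carmona and Hu [9].

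**Paper organization.** Section 2 presents the results for coins, including two examples at the critical bias. Section 3 treats general $P$ and $Q$. The pinning model is studied in Section 4, and an adaptive test is given in Section 5. Section 6 contains the proofs.

**Notation.** We use $\mathbf P,\mathbf E$ for the renewal process, $\mathbb P,\mathbb E$ for $H_0$, and $\mathbb P_1,\mathbb E_1$ for the joint law of $(\tau,X)$ under $H_1$. Norms $\|\cdot\|_s$ are taken under $\mathbb P$. Let $\mathcal F_n=\sigma(X_1,\dots,X_n)$, $\xi_n=w_n-1$, $W_0=Z_0=1$ and $Z_N^*=\max_{0\le n\le N}Z_n$. We write $Z_{i,j}$ for $Z_{j-i}$ computed from $X_{i+1},\dots,X_j$. Finally,
$$\chi=\mathbb E\xi_1^2,\qquad\Delta=\chi\sum_{n\ge1}u_n^2.$$
The relation $a_n\lesssim b_n$ means $a_n\le Cb_n$ with $C$ independent of $n$.

## 2 Testing with Coin Tosses

In this section $P$ is uniform on $\{-1,1\}$ and $w_j=1+\theta X_j$. Thus $\chi=\theta^2$, and (1) reads $\Delta<1$.

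### 2.1 The Critical Bias

About $n^\alpha$ of the first $n$ tosses are biased, so the data resemble a sparse mixture. For $\alpha<1/2$, the number of heads moves by much less than its standard deviation. What this count ignores is that renewals come in clusters. The variable $Z_m$ measures the evidence for a cluster in a window of length $m$. Define
$$\theta_c=\max\big\{\theta\in[0,1]:\ \mathbb EZ_m^{s_\alpha}\le1\text{ for all }m\ge1\big\}.\tag{4}$$
Each moment in (4) is a finite sum over $\{-1,1\}^m$. It is continuous and nondecreasing in $\theta$ (Lemma 6.4), so the set in (4) is the interval $[0,\theta_c]$.

**Theorem 2.1.** *Consider any renewal process with $0<\alpha\le1/2$.*

1. *If $|\theta|>\theta_c$, then $\mu_\theta\perp\mu_{\theta'}$ for every $\theta'\ne\theta$. In particular, $\mu_\theta\perp\mu_0$.*
2. *If $|\theta|<\theta_c$, or if $|\theta|=\theta_c\ne\theta_2$, then $\mu_\theta\ll\mu_0$.*

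**Remark 2.1.** Jensen's inequality, applied conditionally on $X_m$, gives
$$\mathbb EZ_m^{s}\ge u_m^s\,\frac{(1+\theta)^s+(1-\theta)^s}{2}.$$
Taking $s=s_\alpha$ and discarding $(1-\theta)^s$ recovers (2). Hence $\theta_c$ is strictly smaller than the bound in (2) whenever that bound is below $1$.

### 2.2 Two Kinds of Critical Behavior

Theorem 2.1 leaves the critical bias undecided only when $\theta_c=\theta_2$. The next result shows that this exception is necessary. Let $v_n=\Gamma(n+\alpha)/(\Gamma(\alpha)\,n!)$ be the coefficients of $(1-z)^{-\alpha}$.

**Theorem 2.2.** *The following are renewal sequences whose gap laws satisfy $K(n)\asymp n^{-1-\alpha}$.*

1. *Let $\alpha\in(0,1/2)$, $p\in(2^{-\alpha},1)$, $\eta\in(0,1)$ and $u_n=(1-\eta)p^n+\eta v_n$. As $\eta\to0$, $\theta_c$ converges to the root $\theta_0\in(0,1)$ of $p\,\|1+\theta X_1\|_{s_\alpha}=1$. For small $\eta$, we have $\theta_2<\theta_c<1$ and $\mu_{\theta_c}\ll\mu_0$.*
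2. *Let $\alpha\in[0.48,0.5)$ and $u_n=v_n$. Then*
$$\theta_c=\theta_2=\Big(\frac{\Gamma(1-2\alpha)}{\Gamma(1-\alpha)^2}-1\Big)^{-1/2}<1\qquad\text{and}\qquad\mu_{\theta_c}\perp\mu_0.$$

The bound (1) is therefore sharp for some power laws and not for others with the same exponent. The first example also shows that $s_\alpha$ cannot be replaced in (4) by a larger exponent.

## 3 The General Detection Boundary

From now on, $Q\ne P$, $Q\ll P$ and $\mathbb Ew_1^4<\infty$. This includes a Gaussian mean shift.

### 3.1 Which Windows Should Be Counted?

We begin with the heuristic of [14]. If about $n^\alpha$ of $n$ observations are non-null, counting an event $A$ succeeds when
$$n^\alpha\,\mathrm{Prob}_{\text{non-null}}(A)\gg1\vee\sqrt{n\,\mathrm{Prob}_{\text{null}}(A)}.$$
By the Neyman–Pearson lemma, $A$ should be a level set of the likelihood ratio. Suppose that level $t$ is exceeded with null probability $t^{-a}$, where $1<a<2$. The non-null probability is then about $t^{1-a}$. The best level is $t=n^{1/a}$, and the requirement becomes $a<s_\alpha$.

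To make this precise, take $m$ from (C). For constants $a$ and $c$ to be chosen, let $k=\lceil c\log n\rceil$ and $\ell=km$, and define
$$L_i=\prod_{j=1}^kZ_{i+(j-1)m,\,i+jm},\qquad T_n=\sum_{i=0}^{n-\ell}\mathbf 1_{\{L_i\ge n^{1/a}\}}.$$
Here $L_i/u_m^k$ is the likelihood ratio of the window $(i,i+\ell]$, given that $i,i+m,\dots,i+\ell$ are renewals.

**Proposition 3.1.** *Assume $0<\alpha\le1/2$ and (C). There are $a\in(1,s_\alpha)$ with $\mathbb EZ_m^a=1$, $c>0$ and $\delta\in(0,\alpha/4)$ such that, with $r=\ell\lceil n^{\alpha-2\delta}\rceil$ and for all large $n$,*
$$\mathbb P(T_n\ge n^\delta)\le e^{-n^{\delta/2}},\qquad\mathbb P_1(T_n<n^\delta,\ \tau_r\le n)\le e^{-n^\delta}.$$

### 3.2 Approximating the Likelihood Ratio by a Maximum

Decomposing at the last renewal gives $W_N=\sum_{n=0}^NZ_n\mathbf P(\tau_1>N-n)$. This sum could be large because of many moderate terms, which $T_n$ would miss. The following lemma rules this out at the level of moments.

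**Lemma 3.1.** *Consider any renewal process with $\Delta\in(1,\infty]$, and let $1<s\le2$. There is a constant $C$ such that, for all $N$,*
$$C^{-1}\|Z_N^*\|_s\le\|W_N\|_s\le C\|Z_N^*\|_s.$$

### 3.3 The Detection Boundary

Proposition 3.1 and Lemma 3.1 give the two halves of the main theorem.

**Theorem 3.1.** *Consider testing (3) for any renewal process with $0<\alpha\le1/2$.*

1. *If (C) holds, then $R_n\to0$, that is, $\mu_Q\perp\mu_P$.*
2. *If (C) fails and $\Delta\ne1$, then $\sup_N\|W_N\|_s<\infty$ for every $s\in(1,s_\alpha)$. In particular, $\mu_Q\ll\mu_P$ and no test is consistent.*

In the second example of Theorem 2.2, (C) fails at $\theta_c$ although the measures are singular. So the assumption $\Delta\ne1$ cannot be dropped.

The next theorem compares two alternatives. It needs no assumption on $\alpha$ or $\Delta$.

**Theorem 3.2.** *For any renewal process, $\mu_Q\perp\mu_P$ implies $\mu_Q\perp\mu_{Q'}$ for every distribution $Q'\ne Q$.*

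Together with [16], this shows that the measures $\mu_\theta$ are pairwise singular whenever $\sum u_n^2=\infty$.

## 4 Disorder Relevance in the Pinning Model

Assume that $K(n)>0$ for all $n\ge1$ and that
$$K(n)=n^{-1-\alpha+o(1)},\qquad0<\alpha\le1/2.\tag{5}$$
Then $\mathbf E(\tau_1\wedge y)=y^{1-\alpha+o(1)}$, and Lemma 6.2 gives $U_n=n^{\alpha+o(1)}$. So the two uses of $\alpha$ agree.

Let $P$ be a nondegenerate law on $\mathbb R$ with $\lambda(\beta)=\log\mathbb Ee^{\beta X_1}<\infty$ for all real $\beta$. Take $w_j=e^{\beta X_j-\lambda(\beta)}$, and let $Z_n^h$ and $W_n^h$ be defined with $e^hw_j$ in place of $w_j$. The free energy and the critical point are
$$F(\beta,h)=\lim_{n\to\infty}\frac1n\mathbb E\log Z_n^h,\qquad h_c(\beta)=\sup\{h:F(\beta,h)=0\}.$$
We use the following standard facts [15]. The limit is a supremum, by superadditivity. We have $0\le F(\beta,h)\le F(0,h)$. The annealed free energy $F(0,h)$ vanishes for $h\le0$, and for $h>0$ it solves $\sum_nK(n)e^{-nF(0,h)}=e^{-h}$. Thus the annealed critical point is $0$, and $F(0,h)=h^{1/\alpha+o(1)}$ as $h\downarrow0$.

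Define
$$\beta_c=\sup\{\beta\ge0:\mathbb EZ_m^{s_\alpha}\le1\text{ for all }m\}\in[0,\infty].$$
By Lemma 6.4 and continuity, (C) holds exactly when $\beta>\beta_c$. Since $\chi$ is strictly increasing in $\beta\geq 0$, at most one $\beta>0$ has $\Delta=1$. We call it $\beta_2$ when it exists.

**Theorem 4.1.** *Assume (5), and let $\beta>0$.*

1. *We have $h_c(\beta)>0$ if and only if $\beta>\beta_c$. In that case $W_n\to0$ almost surely under $\mathbb P$.*
2. *If $\beta<\beta_c$, or if $\beta=\beta_c$ and $\Delta\ne1$, then $W_n$ converges in $L^s$ for every $s\in(1,s_\alpha)$, and $F(\beta,h)=h^{1/\alpha+o(1)}$ as $h\downarrow0$.*

Thus disorder changes neither the critical point nor the critical exponent below $\beta_c$, and it changes the critical point above $\beta_c$.

**Remark 4.1.** Symmetric $\pm1$ disorder is the coin model with $\theta=\tanh\beta$. By Theorem 2.2, $\beta_2<\beta_c<\infty$ occurs for every $\alpha\in(0,1/2)$, and $\beta_c=\beta_2$ occurs for $\alpha\in[0.48,0.5)$. In the second example, $W_n\to0$ at $\beta_c$ although $h_c(\beta_c)=0$. This differs from the nearest-neighbor directed polymer, where weak disorder holds at the critical temperature [18].

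## 5 An Adaptive Test

The statistic $T_n$ depends on $K$ and $Q$. Suppose that $P$ has full support on a finite set $\mathcal X$. We can then replace the local likelihood ratio by a maximized one.

Cut the window $(i,i+km]$ into $k$ consecutive words of length $m$, and let $\widehat p_{i,k,m}$ be their empirical distribution. Let $\widehat T_n$ be the number of triples $(i,k,m)$ with $0\le i\le n-km$, $1\le k\le(\log n)^2$ and $1\le m\le\log\log\log n$ such that
$$k\,D(\widehat p_{i,k,m}\,\|\,P^{\otimes m})\ge\log n,\tag{6}$$
where $D$ is the Kullback–Leibler divergence.

**Theorem 5.1.** *The test that rejects when $\widehat T_n\ge e^{\sqrt{\log n}}$ has vanishing Type-I error. If $0<\alpha\le1/2$ and (C) holds, its Type-II error vanishes along every sequence of $n$ with $\log U_n/\log n\to\alpha$. Under (5), this is the full sequence.*

## 6 Proofs

Section 6.1 collects the technical lemmas, which are proved in Section 6.7. The results of Section 3 are proved first, since the others depend on them.

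### 6.1 Technical Lemmas

For $n\ge1$, let $Y_n=\sum_{j=0}^{n-1}Z_jK(n-j)$. It is $\mathcal F_{n-1}$-measurable. For $j\ge0$ and $k\ge1$, let $y_j(k)=\mathbb E(Y_{j+k}\mid\mathcal F_j)$.

**Lemma 6.1.** *We have $W_n-W_{n-1}=\xi_nY_n$, $Y_n\le W_{n-1}$, $Z_n\le W_n$, and $Z_{i,k}\ge Z_{i,j}Z_{j,k}$ for $i\le j\le k$. Moreover,*
$$y_{j-1}(1)=Y_j,\qquad y_j(k)=y_{j-1}(k+1)+u_k\xi_jY_j,\qquad0\le y_j(k)\le Z_j^*.$$

**Lemma 6.2.** *For any renewal process,*
$$n+1\le U_n\,\mathbf E[\tau_1\wedge(n+1)]\le2(n+1),\qquad U_n\le\frac1{\mathbf P(\tau_1>n)},\qquad\mathbf P(\tau_r>n)\le\frac{2r}{U_n}.$$

**Lemma 6.3.** *If $\mathbb EZ_n^s\le1$ for all $n$, then $\mathbb P(\sup_nZ_n>t)\le t^{-s}$ for all $t\ge1$.*

**Lemma 6.4.** *For $s\in(1,2]$, both $\mathbb EZ_n^s$ and $\mathbb EW_n^s$ are nondecreasing in $\theta\in[0,1]$ in the coin model, and in $\beta\ge0$ in the pinning model.*

**Lemma 6.5** (Burkholder and Gundy [7]). *Let $M$ be a square-integrable martingale with $M_0=0$ and predictable quadratic variation $\langle M\rangle$. For $0<p\le2$, we have $\mathbb E|M_N|^p\le C_p\,\mathbb E\langle M\rangle_N^{p/2}$, where $C_p$ depends only on $p$.*

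### 6.2 Proofs of Proposition 3.1, Lemma 3.1 and Theorem 3.1

*Proof of Proposition 3.1.* The function $\varphi(s)=\mathbb EZ_m^s$ is continuous and convex on $[1,2]$. We have $\varphi(1)=u_m<1$, since $u_m=1$ would force $\alpha=1$. By (C), there is $a\in(1,s_\alpha)$ with $\varphi(a)=1$. Convexity gives
$$b:=\varphi'(a)=\mathbb E[Z_m^a\log Z_m]\in(0,\infty).$$
Since $1-1/a<\alpha$, we can choose $\varepsilon,\delta>0$ with $(1-1/a)(1+2\varepsilon)<\alpha-4\delta$. Put $c=(1+\varepsilon)/(ab)$ and $t=n^{1/a}$.

Under $H_0$ we have $\mathbb EL_i^a=1$, so $\mathbb P(L_i\ge t)\le1/n$. Split $T_n$ into $\ell$ sums according to $i$ modulo $\ell$. Each sum $B$ is binomial with mean at most one, so $\mathbb Ee^B\le e^2$. Therefore
$$\mathbb P(T_n\ge n^\delta)\le\ell\exp(2-n^\delta/\ell),$$
which proves the first bound.

Under the probability measure $d\widehat{\mathbb P}=L_0^a\,d\mathbb P$, the variable $\log L_0$ is a sum of $k$ i.i.d. terms with mean $b$. Since $kb=(1+\varepsilon+o(1))\log t$, the law of large numbers gives $\widehat{\mathbb P}(t\le L_0\le t^{1+2\varepsilon})\to1$. Hence, for large $n$,
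$$
\begin{aligned}
q:=\mathbb P_1(L_0\ge t)&\ge\mathbb P_1(L_0\ge t;\ m,2m,\dots,km\in\tau)=\mathbb E[L_0\mathbf 1_{\{L_0\ge t\}}]\\
&=\widehat{\mathbb E}[L_0^{1-a}\mathbf 1_{\{L_0\ge t\}}]\ge\tfrac12n^{-(1-1/a)(1+2\varepsilon)}\ge n^{-\alpha+4\delta}.
\end{aligned}
$$

Let $N=\lceil n^{\alpha-2\delta}\rceil$, and consider the windows that start at $\tau_{j\ell}$ for $0\le j<N$. Every gap is at least one, so the $j$th window lies in $(\tau_{j\ell},\tau_{(j+1)\ell}]$. By the renewal property, the events $\{L_{\tau_{j\ell}}\ge t\}$ are independent under $\mathbb P_1$, each with probability $q$. On $\{\tau_r\le n\}$, all these windows are included in $T_n$. Since $Nq\ge n^{2\delta}$, Chernoff's inequality gives
$$\mathbb P_1(T_n<n^\delta,\ \tau_r\le n)\le\exp(-n^{2\delta}/8)$$
for large $n$. This proves the second bound. ∎

*Proof of Lemma 3.1.* The first inequality follows from $Z_n\le W_n$ and Doob's inequality.

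For the second, fix $m$ such that $\kappa=\sum_{k=1}^mu_k^2$ satisfies $\chi\kappa>1$. Define
$$J_j=\sum_{k=1}^my_j(k)^2,\qquad H_j=\sum_{k=1}^mu_k\,y_{j-1}(k+1),\qquad S=\sum_{j=1}^NY_j^2.$$
By Lemma 6.1,
$$J_j=\sum_{k=2}^{m+1}y_{j-1}(k)^2+2\xi_jY_jH_j+\kappa\xi_j^2Y_j^2\ \ge\ J_{j-1}+(\chi\kappa-1)Y_j^2+d_j,$$
where $d_j=2\xi_jY_jH_j+\kappa(\xi_j^2-\chi)Y_j^2$. The variables $Y_j$ and $H_j$ are $\mathcal F_{j-1}$-measurable, and $\mathbb Ew_1^4<\infty$. So $M_N=\sum_{j=1}^Nd_j$ is a square-integrable martingale. Summing over $j$ and using $J_0\ge0$ and $J_N\le m(Z_N^*)^2$, we obtain
$$(\chi\kappa-1)S\le m(Z_N^*)^2+|M_N|.\tag{7}$$

Lemma 6.1 also gives $Y_j\le Z_{j-1}^*$ and $H_j\le mZ_{j-1}^*$. Hence $\langle M\rangle_N\lesssim(Z_N^*)^2S$. Put $A=\mathbb ES^{s/2}$ and $B=\mathbb E(Z_N^*)^s$, which are both finite. Raise (7) to the power $s/2$, and apply Lemma 6.5 with $p=s/2$ and then the Cauchy–Schwarz inequality:
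$$A\lesssim B+\mathbb E\big[(Z_N^*)^{s/2}S^{s/4}\big]\le B+\sqrt{AB}.$$
Thus $A\lesssim B$, uniformly in $N$. Finally, $\langle W\rangle_N=\chi S$, so Lemma 6.5 with $p=s$ gives $\mathbb E|W_N-1|^s\lesssim A$. Since $B\ge1$, the lemma follows. ∎

*Proof of Theorem 3.1.* Assume (C). There are infinitely many $n$ with $U_n\ge n^{\alpha-\delta}$. Along these $n$, Lemma 6.2 gives
$$\mathbf P(\tau_r>n)\lesssim n^{-\delta}\log n.\tag{8}$$
By Proposition 3.1, both errors of the test $\mathbf 1_{\{T_n\ge n^\delta\}}$ vanish along this sequence. Since $R_n$ is nonincreasing, $R_n\to0$.

Now assume that (C) fails. Expanding $w_j=1+\xi_j$ gives the orthogonal decomposition
$$W_N=\sum_{I\subset[1,N]}\mathbf P(I\subset\tau)\prod_{j\in I}\xi_j.\tag{9}$$
If $\Delta<1$, it follows that $\mathbb EW_N^2\le\sum_{k\ge0}\Delta^k<\infty$. If $\Delta>1$, Lemma 6.3 shows that $\sup_nZ_n\in L^s$ for every $s<s_\alpha$, and Lemma 3.1 bounds $\|W_N\|_s$. In both cases $W_N$ is uniformly integrable, so $\mu_Q\ll\mu_P$. ∎

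### 6.3 Proofs of Theorem 3.2 and Theorem 2.1

We recall two standard facts about likelihood ratio martingales. We have $\mu_Q\perp\mu_P$ if and only if $\mu_Q(\sup_nW_n<\infty)=0$, and $\mu_Q\ll\mu_P$ if and only if this probability is one.

*Proof of Theorem 3.2.* Let $\pi_n=Y_n/W_{n-1}\in[0,1]$, with $0/0=0$, and let $A_N=\sum_{n\le N}\pi_n^2$. By Bayes' formula, $\pi_n=\mathbb P_1(n\in\tau\mid\mathcal F_{n-1})$. Hence $\mathbb E_1(\xi_n\mid\mathcal F_{n-1})=\chi\pi_n$. Under $\mu_Q$,
$$\log W_N=\sum_{n\le N}\log(1+\pi_n\xi_n)\le\chi A_N+\sum_{n\le N}\pi_n(\xi_n-\chi\pi_n).$$
The last sum is a martingale with predictable quadratic variation $O(A_N)$. It converges on $\{A_\infty<\infty\}$, so $W_N$ is bounded on that event. Singularity therefore implies $\mu_Q(A_\infty=\infty)=1$.

Choose $k\ge1$ with $u_k>0$. Choose bounded functions $f,g$ with $Pf=Pg=0$, $Qf\ne0$ and $Qg\ne Q'g$. Centered indicators suffice. Set
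$$\zeta_n=f(X_n)\big(g(X_{n+k})-u_kQ'g\big),\qquad c=u_k\,Qf\,(Qg-Q'g)\ne0.$$
Given $\mathcal F_{n-1}$ and $n\notin\tau$, the mean of $\zeta_n$ is zero under both models. Given $\mathcal F_{n-1}$ and $n\in\tau$, it is zero under $Q'$ and $c$ under $Q$. So the conditional mean of $\zeta_n$ given $\mathcal F_{n-1}$ is zero under $\mu_{Q'}$ and $c\pi_n$ under $\mu_Q$.

Split the indices $n$ into residue classes modulo $k+1$. Under $\mu_{Q'}$, this writes $\sum_{n\le N}\pi_n\zeta_n$ as a sum of $k+1$ martingales, each with predictable quadratic variation $O(A_N)$. Under $\mu_Q$, the same holds for $\sum_{n\le N}\pi_n(\zeta_n-c\pi_n)$. By the martingale strong law, each of these martingales is $o(A_N)$ almost surely on $\{A_\infty=\infty\}$. Thus the event
$$\Big\{A_\infty=\infty,\ \ A_N^{-1}\sum_{n\le N}\pi_n\zeta_n\to c\Big\}$$
has probability one under $\mu_Q$ and zero under $\mu_{Q'}$. ∎

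*Proof of Theorem 2.1.* By symmetry, take $\theta>0$. Condition (C) holds exactly when $\theta>\theta_c$. Theorems 3.1 and 3.2 then cover every case except $\theta=\theta_2<\theta_c$. In that case, $W_N$ is bounded in some $L^s$ with $s>1$ at bias $\theta_c$. By Lemma 6.4, the same holds at bias $\theta$. ∎

### 6.4 Proof of Theorem 2.2

The second sequence is the case $\eta=1$ of the first. Both $p^n$ and $v_n$ are log-convex, and hence so is $u_n$. By Kaluza's theorem [19], a bounded positive log-convex sequence with $u_0=1$ is a renewal sequence. The gap law is proper because $\sum u_n=\infty$. It is positive everywhere because the ratios $u_{n+1}/u_n$ increase strictly and
$$u_nK(n+1)=\sum_{j=1}^nK(j)\,(u_{n+1}u_{n-j}-u_nu_{n+1-j}).$$

The generating function $U(z)=(1-\eta)/(1-pz)+\eta(1-z)^{-\alpha}$ is positive on $(-\infty,1)$ and has nonzero imaginary part off the real axis. So $1-\sum_nK(n)z^n=1/U(z)$ is analytic on $\mathbb C\setminus[1,\infty)$, and it is asymptotic to $(1-z)^\alpha/\eta$ at $z=1$. The transfer theorem of singularity analysis [13] gives $K(n)\sim\alpha n^{-1-\alpha}/(\eta\Gamma(1-\alpha))$.

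*Proof of Part 1.* As $\theta$ goes from $0$ to $1$, the norm $\|w_1\|_{s_\alpha}$ increases strictly from $1$ to $2^\alpha$. So $\theta_0$ is well defined. If $\theta>\theta_0$, then $\|Z_1\|_{s_\alpha}=u_1\|w_1\|_{s_\alpha}>1$ for small $\eta$, and so $\theta_c<\theta$.

Let $\theta<\theta_0$, and choose $s\in(s_\alpha,2)$ with $p\|w_1\|_s<1$. We have $\mathbb EW_N^s=\mathbb E_1W_N^{s-1}$. Let $\tau$ be the true renewal process and $\tau'$ the copy that is averaged inside $W_N$. Integrating out the tosses off $\tau$ by Jensen's inequality gives
$$\mathbb EW_N^s\le\mathbb E_1\Big(\sum_{I}\mathbf P'(\tau'\cap\tau\cap[0,N]=I)\prod_{j\in I\setminus\{0\}}w_j\Big)^{s-1},$$
where $I$ ranges over the subsets of $\tau\cap[0,N]$ that contain $0$.

For $d\ge2$, put $\bar u_d=\mathbf P(d\in\tau,1\notin\tau)=u_d-u_1u_{d-1}$. The probability in the last display is at most a product over consecutive points $i<i+d$ of $I$. The factor is $u_1$ if $d=1$. If $d\ge2$, it is $\bar u_d$ when $i+1\in\tau$, because $\tau'$ must then avoid $i+1$, and it is $u_d$ otherwise.

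Now use the subadditivity of $x^{s-1}$, the identity $\int w^{s-1}dQ=\mathbb Ew_1^s$ and the renewal property of $\tau$. We obtain $\mathbb EW_N^s\le\sum_{k\ge0}(\Psi\,\mathbb Ew_1^s)^k$, where
$$\Psi=u_1^s+\sum_{d\ge2}\big(u_1u_{d-1}\bar u_d^{\,s-1}+\bar u_du_d^{s-1}\big)\le u_1^s+2\sum_{d\ge2}u_d\bar u_d^{\,s-1}.$$
Uniformly in $\eta$, we have $u_d\lesssim d^{\alpha-1}$. Since $p-u_1=\eta(p-\alpha)$, we also have
$$\bar u_d=(1-\eta)p^{d-1}(p-u_1)+\eta(v_d-u_1v_{d-1})\lesssim\eta\,d^{\alpha-1}.$$
Because $s(1-\alpha)>1$, it follows that $\Psi\to p^s$ as $\eta\to0$. So $W_N$ is bounded in $L^s$ for small $\eta$, and Theorem 2.1 gives $\theta_c\ge\theta$. This proves $\theta_c\to\theta_0$.

As $\eta\to0$, $\theta_2$ converges to the root of $p\|w_1\|_2=1$. This root is smaller than $\theta_0$, because $\|w_1\|_2>\|w_1\|_{s_\alpha}$ for $\theta>0$. Theorem 2.1 gives the last claim. ∎

*Proof of Part 2.* The formula for $\theta_2$ is Gauss's identity $\sum_{n\ge0}v_n^2=\Gamma(1-2\alpha)/\Gamma(1-\alpha)^2$. By (1) and Theorem 2.1, it suffices to prove $\theta_2<1$ and $\mu_{\theta_2}\perp\mu_0$.

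*Step 1: the two-replica renewal.* Take $\chi=\theta_2^2$. Then $(\chi u_n^2)_{n\ge1}$ is the gap law of a renewal process $\sigma$. Let $g(y)=\mathbf P(y\in\sigma)$ and $G(y)=\sum_{0\le k\le y}g(k)$. Put $\varepsilon=1-2\alpha\le0.04$ and $c=1/\Gamma(\alpha)\ge\alpha$. Gautschi's inequality gives
$$c(n+1)^{\alpha-1}\le u_n\le cn^{\alpha-1},\qquad n\ge1.$$
Comparing sums with integrals, we get $\mathbf P(\sigma_1>y)\ge\chi c^2(y+2)^{-\varepsilon}/\varepsilon$ and $1\le\chi c^2(1+1/\varepsilon)$. We also get $\mathbf P(\sigma_1>y)\lesssim y^{-\varepsilon}$. Taking $y=0$ in the first bound and using Lemma 6.2,
$$\chi c^2\le2^\varepsilon\varepsilon,\qquad y^\varepsilon\lesssim G(y)\le(1+\varepsilon)(y+2)^\varepsilon.\tag{10}$$
In particular, $\theta_2<1$.

*Step 2: reduction to a third moment.* Changing finitely many tosses changes all the $W_n$ by a bounded factor. So $\{\sup_nW_n<\infty\}$ is invariant under finite permutations of the i.i.d. excursions between renewals. By the Hewitt–Savage law, $\mu_{\theta_2}$ is either singular or absolutely continuous with respect to $\mu_0$.

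Suppose it is absolutely continuous, and define $V_n=\mathbb E(W_{2n}\mid X_{n+1},\dots,X_{2n})-1$. Then
$$\|V_n\|_1\le\|W_{2n}-W_n\|_1\to0.$$
The variable $V_n$ is the part of (9) with $\emptyset\ne I\subset(n,2n]$. Therefore
$$\mathbb EV_n^2=\chi\sum_{n<i\le2n}u_i^2\,G(2n-i)\gtrsim1.$$
We show below that $\mathbb EV_n^3\lesssim1$. Since $V_n\ge-1$, this gives $\mathbb E|V_n|^3\lesssim1$, which contradicts $(\mathbb EV_n^2)^2\le\mathbb E|V_n|\,\mathbb E|V_n|^3$.

*Step 3: expansion.* We organize the third moment as in [8]. Expand $V_n^3$ over triples of nonempty sets $I_1,I_2,I_3$. Since $\mathbb E\xi_1=\mathbb E\xi_1^3=0$, a triple contributes only if each point of its union lies in exactly two of the sets. Label each point by the set that misses it. Split the ordered union into maximal stretches with the same label.

Suppose there are $r$ stretches, with endpoints $a_i\le b_i$. Then $r\ge2$, and there are $3\cdot2^{r-1}$ label sequences. Put $y_i=b_i-a_i$ and $x_i=a_i-b_{i-1}\ge1$. Summing over the interior of stretch $i$ gives the factor $\chi g(y_i)$. For $i\ge3$, one of the two sets in stretch $i$ last appeared at $b_{i-1}$, and the other at $b_{i-2}$. Hence each label sequence contributes
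$$\sum u_{a_1}^2u_{a_2}\prod_{i=1}^r\chi g(y_i)\prod_{i=2}^ru_{x_i}\prod_{i=3}^ru_{x_{i-1}+y_{i-1}+x_i},\tag{11}$$
where all endpoints lie in $(n,2n]$.

*Step 4: a contraction estimate.* Define
$$\Phi(x,x')=\chi u_{x'}\sum_{y\ge0}g(y)\,u_{x+y+x'}.$$
For $z\ge2$, integration by parts and (10) give
$$\sum_{y\ge0}g(y)(z+y)^{\alpha-1}=(1-\alpha)\int_0^\infty G(t)(z+t)^{\alpha-2}dt\le(1+\varepsilon)\frac{1-\alpha}{\alpha}z^{-\alpha}.$$
Also,
$$\sum_{x'\ge1}(x')^{\alpha-5/4}(x+x')^{-\alpha}\le x^{-\alpha}\int_0^xt^{\alpha-5/4}dt+\int_x^\infty t^{-5/4}dt=\Big(\frac1{\alpha-1/4}+4\Big)x^{-1/4}.$$
Combining these bounds, for $\alpha\in[0.48,0.5)$ we get
$$\sum_{x'\ge1}\Phi(x,x')(x')^{-1/4}\le2^\varepsilon\varepsilon(1+\varepsilon)\frac{1-\alpha}\alpha\Big(\frac1{\alpha-1/4}+4\Big)x^{-1/4}\le0.4\,x^{-1/4}.\tag{12}$$

In (11), bound $u_{a_1}^2u_{a_2}$ by a constant times $n^{3\alpha-3}$. Summing over $a_1$ gives a factor $n$, and summing over $y_1$ and $y_r$ gives $O(n^{2\varepsilon})$. Summing over the other $y_i$ produces $\prod_{i=3}^r\Phi(x_{i-1},x_i)$. Insert the factor $(n/x_r)^{1/4}\ge1$, and apply (12) to $x_r,\dots,x_3$ in turn. Up to a constant independent of $r$ and $n$, (11) is at most
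$$n^{3\alpha-2+2\varepsilon}(0.4)^{r-2}\sum_{1\le x\le n}u_x(n/x)^{1/4}\lesssim n^{4\alpha-2+2\varepsilon}(0.4)^{r-2}=(0.4)^{r-2}.$$
Thus $\mathbb EV_n^3\lesssim\sum_r(0.8)^r<\infty$, as required. ∎

### 6.5 Proof of Theorem 4.1

*Proof of the shift for $\beta>\beta_c$.* Theorem 3.1 gives singularity, so $W_n\to0$ under $\mathbb P$. Take $\delta$ and $r=n^{\alpha-2\delta+o(1)}$ from Proposition 3.1, and let $B_n=\{T_n\ge n^\delta\}$.

We first bound the Type-II error with a pinned endpoint. Put $y=n^{1-\delta}$. If $\tau_i=n$, then either one of the first $i$ gaps is at least $y$, or the gaps truncated at $y$ sum to $n$. Use a union bound in the first case and the exponential Markov inequality in the second. For $i<r$ this gives
$$\mathbf P(\tau_i=n)\le r\sup_{x\ge y}K(x)+e^{-n/y}\Big(1+\frac{2\,\mathbf E(\tau_1\wedge y)}y\Big)^r.$$
By (5), $r\,\mathbf E(\tau_1\wedge y)/y\to0$ and $\sup_{x\ge y}K(x)\le n^{-1-\alpha+3\delta/2+o(1)}$. Hence, for large $n$,
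$$\mathbb E[Z_n\mathbf 1_{B_n^c}]=\mathbb P_1(B_n^c,\ n\in\tau)\le e^{-n^\delta}+\sum_{i<r}\mathbf P(\tau_i=n)\le n^{\alpha-1-2\delta}.$$

Choose $\rho<1$ such that $\rho(1-\alpha+2\delta)\ge1-\alpha+\delta$ and $\rho(1+\alpha)>1+\alpha-\delta/2$. By Hölder's inequality, $\mathbb EZ_n\le1$ and Proposition 3.1,
$$\mathbb EZ_n^\rho\le\mathbb P(B_n)^{1-\rho}+\big(\mathbb E[Z_n\mathbf 1_{B_n^c}]\big)^\rho\lesssim(n+1)^{\alpha-1-\delta}.\tag{13}$$

We now insert (13) into the fractional moment recursion of [11]. Let $A_n(h)=\mathbb E(Z_n^h)^\rho$ and fix $k\ge1$. For $n\ge k$, decompose $Z_n^h$ according to the gap from $j<k$ to $i\ge k$. Subadditivity of $x^\rho$, independence and $\mathbb Ew_1^\rho\le1$ give
$$A_n(h)\le\Theta_k(h)\max_{l<n}A_l(h),\qquad\Theta_k(h)=e^{\rho h}\sum_{j=0}^{k-1}A_j(h)\sum_{i\ge k}K(i-j)^\rho.$$
By (5), (13) and $\delta<\alpha/4$,
$$\Theta_k(0)\lesssim\sum_{j=0}^{k-1}(j+1)^{\alpha-1-\delta}(k-j)^{-\alpha+\delta/2}\lesssim k^{-\delta/2}.$$
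Fix $k$ with $\Theta_k(0)<1$. By continuity, $\Theta_k(h)<1$ for some $h>0$. For this $h$, the sequence $A_n(h)$ is bounded. Since $\mathbb E\log Z_n^h\le\rho^{-1}\log A_n(h)$, we get $F(\beta,h)=0$. Hence $h_c(\beta)>0$. ∎

*Proof of Part 2.* The martingale $W_n$ is bounded in $L^s$ by Theorem 3.1, together with Lemma 6.4 if $\beta=\beta_2<\beta_c$. It therefore converges in $L^s$ to a limit $W_\infty$ with mean one. The passage from this to the free energy follows Lacoin [21].

Let $\nu_n$ be the posterior law of $\tau$ given $X_1,\dots,X_n$, and let $N_n=|\tau\cap[1,n]|$. Fix $\varepsilon\in(0,\alpha/2)$. By Lemma 6.2,
$$\mathbb E\big[W_n\,\nu_n(N_n<n^{\alpha-\varepsilon})\big]=\mathbf P(N_n<n^{\alpha-\varepsilon})\to0.$$
So $\nu_n(N_n<n^{\alpha-\varepsilon})\to0$ in probability on $\{W_\infty>0\}$. It follows that $\mathbb E\int N_n\,d\nu_n\ge c\,n^{\alpha-\varepsilon}$ for some $c>0$ and all large $n$.

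By Jensen's inequality, $\log W_n^h\ge\log W_n+h\int N_n\,d\nu_n$. For large $n$ and $h\ge0$, we also have
$$W_n\ge\mathbf P(\tau_1>n)\ge n^{-1},\qquad Z_{n+1}^h\ge w_{n+1}W_n^h\min_{1\le j\le n+1}K(j)\ge w_{n+1}W_n^h\,n^{-2}.$$
Therefore
$$(n+1)F(\beta,h)\ge\mathbb E\log Z_{n+1}^h\ge c\,h\,n^{\alpha-\varepsilon}-3\log n+\mathbb E\log w_1.$$
Take $n=\lceil h^{-1/(\alpha-2\varepsilon)}\rceil$. For small $h$, the right side exceeds one. Since $\varepsilon$ is arbitrary, $F(\beta,h)\ge h^{1/\alpha+o(1)}$. The bound $F(\beta,h)\le F(0,h)$ gives the reverse inequality. ∎

*Completion of Part 1.* Part 2 gives $h_c(\beta)=0$ for all $\beta\le\beta_c$, except possibly when $\beta=\beta_c=\beta_2$. The function $(\beta,h)\mapsto F(\beta,h+\lambda(\beta))$ is convex and nonnegative, so its zero set is convex. Hence $h_c(\beta)-\lambda(\beta)$ is concave. It is finite because $F(\beta,h)\ge h+\log K(1)+\mathbb E\log w_1$. Thus $h_c$ is continuous on $(0,\infty)$, which settles the remaining case. ∎

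### 6.6 Proof of Theorem 5.1

By the method of types, (6) has null probability at most $(k+1)^{|\mathcal X|^m}/n$. Summing over all triples gives
$$\mathbb E\widehat T_n\le\exp\big((\log\log n)^{O(1)}\big)=o\big(e^{\sqrt{\log n}}\big).$$
Markov's inequality controls the Type-I error.

Under (C), the parameters $m$ and $k$ of Proposition 3.1 lie in the allowed range for large $n$. If $L_i\ge n^{1/a}$, the variational formula for relative entropy and $\mathbb EZ_m^a=1$ give
$$\log n\le a\log L_i=k\int\log Z_m^a\,d\widehat p_{i,k,m}\le k\,D(\widehat p_{i,k,m}\,\|\,P^{\otimes m}).$$
Hence $\widehat T_n\ge T_n$. Proposition 3.1 and (8) control the Type-II error. ∎

### 6.7 Proofs of Technical Lemmas

*Proof of Lemma 6.1.* For $j<n$,
$$\mathbb E(Y_n\mid\mathcal F_j)=\mathbf E\Big[\mathbf 1_{\{n\in\tau\}}\prod_{i\in\tau\cap[1,j]}w_i\Big].$$
Subtracting the same expression with $j-1$ in place of $j$ leaves $\xi_jY_ju_{n-j}$, by the renewal property at $j$. This is the recursion for $y_j(k)$. The same subtraction without the indicator gives $W_j-W_{j-1}=\xi_jY_j$. The three inequalities in the first sentence of the lemma follow by inserting or removing an indicator.

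Finally, for $n>j$,
$$\mathbb E(Y_n\mid\mathcal F_j)=\sum_{i\le j}K(n-i)Z_i+\sum_{j<i<n}K(n-i)\,\mathbb E(Y_i\mid\mathcal F_j).$$
The weights sum to at most one, so induction on $n$ bounds this by $Z_j^*$. ∎

*Proof of Lemma 6.2.* The stopping time $N=\min\{j:\tau_j>n\}$ has mean $U_n$. The first $N$ gaps, each truncated at $n+1$, have a sum between $n+1$ and $2n+1$. Wald's identity gives the first claim. The second holds because $N$ is at most the index of the first gap larger than $n$. If $\tau_r>n$, the first $r$ truncated gaps sum to at least $n+1$. Markov's inequality and the first claim then give the third. ∎

*Proof of Lemma 6.3.* Fix $N$, and let $p=\mathbb P(Z_N^*>t)$. Stop at the first $n\le N$ with $Z_n>t$, and restart from that time. The observations after this stopping time are again i.i.d. By supermultiplicativity, with probability at least $p^k$ there is $1\le n\le kN$ with $Z_n>t^k$. A union bound and Markov's inequality give $p^k\le kN\,t^{-ks}$. Take $k$th roots, let $k\to\infty$, and then let $N\to\infty$. ∎

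*Proof of Lemma 6.4.* Let $w$ and $w'$ correspond to a smaller and a larger parameter. Both are nondecreasing functions of the observation with mean one, and $w'-w$ changes sign once, from negative to positive.

Replace $w$ by $w'$ one site at a time. Given the other sites, the quantity of interest has the form $\phi(w)$, where $\phi(x)=(A+Bx)^s$ with $A,B\ge0$. Since $\phi'(w)$ is nondecreasing in the observation, there is a constant $c$ with $\phi'(w)\le c$ on $\{w'<w\}$ and $\phi'(w)\ge c$ on $\{w'>w\}$. By convexity,
$$\phi(w')-\phi(w)\ge\phi'(w)(w'-w)\ge c\,(w'-w).$$
The right side has mean zero. ∎
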